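\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\Minf}{M(\infty)}
\newcommand{\gbar}{\overline{g}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title[Optimal pinching and conformal dimension]{Optimal pinching and conformal dimension for three-manifolds with negative curvature near infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which metric spaces occur as the boundary at infinity of a three-manifold with pinched negative curvature near infinity, and how well the curvature can be pinched once the boundary is given. Up to quasisymmetry, the boundaries are exactly the doubling, linearly locally contractible closed surfaces. If such a surface has conformal dimension $Q$, the infimum of $b/a$ over its realizations with $-b^2\le\sec\le-a^2$ is $Q-1$. Thus Pansu's lower bound for pinching is sharp in the quasi-isometry class of every pinched Cartan--Hadamard three-manifold.
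\end{abstract}
\maketitle

A Cartan--Hadamard manifold $M^{n+1}$ with
\begin{equation}\label{pinch}
-\infty<-b^2\le\sec\le-a^2<0
\end{equation}
is compactified by its sphere at infinity $\Minf$, and the ratio $b/a$ limits how rough this sphere can be. Anderson and Schoen \cite{AS} showed in 1985 that $\Minf$ has a $C^{a/b}$ structure. Bahuaud and Marsh \cite{BM} extended this structure to the whole compactification. They assumed \eqref{pinch} only outside an \textit{essential subset}, a compact domain $K$ with convex boundary whose outward normal exponential map parametrizes $\overline{M\setminus K}$. A second limitation is due to Pansu \cite{P89}: the conformal dimension of $\Minf$, which is a quasi-isometry invariant of $M$, is at most $1+(n-1)b/a$.

These theorems pass from the curvature to the boundary. Two questions go in the other direction. Which metric spaces occur at infinity? And once the boundary is prescribed, how small can $b/a$ be? The second is the optimal pinching problem, in the quasi-isometric form studied in \cite{P08,P16}. We answer both in dimension three.

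Define a \textit{pinched end} to be a manifold $Y\times[0,\infty)$, where $Y$ is a closed connected surface, with a metric $dr^2+\gamma_r$ that satisfies \eqref{pinch} and makes $Y\times\{0\}$ convex with respect to $\partial_r$. The ends outside an essential subset of a three-manifold have this form. The boundary at infinity is $Y$, equipped with a visual metric as recalled in Section \ref{sec:notation}.

A compact metric space $Z$ is \textit{doubling} if every ball is covered by boundedly many balls of half the radius. It is \textit{linearly locally contractible} if, for some $L$, every small ball $B(x,t)$ is contractible in $B(x,Lt)$. Both properties are invariant under quasisymmetries. The \textit{conformal dimension} $Q(Z)$ is the infimum of the $q$ for which $Z$ is quasisymmetric to an Ahlfors $q$-regular space. It is finite if $Z$ is connected and doubling \cite[Chapter 14]{He}. Our main result is the following.

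\begin{theorem}\label{thm:main}
Let $Z$ be a metric space.
\begin{enumerate}
\item $Z$ is quasisymmetric to the boundary of a pinched end if and only if $Z$ is a doubling, linearly locally contractible, closed connected surface.
\item In that case the infimum of $b/a$ over all such ends is
\[ Q(Z)-1. \]
\item If $Z$ is a sphere, the infimum is unchanged when the end is required to be the complement of a ball in a Cartan--Hadamard manifold satisfying \eqref{pinch} everywhere.
\end{enumerate}
\end{theorem}

\begin{cor}\label{cor:qi}
Let $M$ be a Cartan--Hadamard three-manifold with pinched negative curvature. Among the Cartan--Hadamard three-manifolds that are quasi-isometric to $M$ and satisfy \eqref{pinch}, the infimum of $b/a$ is $Q(\Minf)-1$. In particular, $M$ is quasi-isometric to such manifolds with curvature arbitrarily close to $-1$ if and only if $Q(\Minf)=2$.
\end{cor}

\begin{cor}\label{cor:holder}
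Every doubling, linearly locally contractible closed surface is bi-H\"older homeomorphic to a smooth Riemannian surface.
\end{cor}

The lower bound in part (2) is Pansu's, and the necessity in part (1) is elementary. What is new is the construction of the metrics. Pansu determined the optimal pinching for families of homogeneous spaces \cite{P08}, where a left-invariant metric supplies the upper bound. Here no symmetry is assumed and no three-manifold is given in advance. The closest existence theorem known to us is that of Bonk and Kleiner \cite{BK}: an Ahlfors $2$-regular, linearly locally contractible sphere is quasisymmetric to the boundary of hyperbolic space. Theorem \ref{thm:main} is a counterpart for every conformal dimension. It applies, for instance, to the visual sphere of any expanding Thurston map without periodic critical points \cite{BoMe}. It also shows that, for a given boundary, the supremum of the exponents $a/b$ in the theorems of \cite{AS,BM} is $1/(Q-1)$. The infimum in (2) need not be attained. The Heintze group defined by a $2\times2$ Jordan block has $Q=2$ but is not quasi-isometric to hyperbolic space \cite{Xie}.

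The paper is organized as follows. Section \ref{sec:notation} fixes notation and proves the necessary conditions. In Section \ref{sec:graphs} we draw well separated graphs on $Z$ at each scale. In Section \ref{sec:tower} we use them to approximate $Z$ by a tower of smooth surfaces joined by Lipschitz maps. Section \ref{sec:straight} contains the main step. There the maps are replaced by diffeomorphisms whose singular values satisfy $\sigma_1^{p-1}\le\sigma_2\le\sigma_1$ at every point, for a given $p>Q$. This is done by solving the equation of constant curvature $-1$ for a metric whose conformal class depends on its own conformal factor. In Section \ref{sec:metric} we assemble the surfaces into a three-manifold.

\section{Notation and basic estimates}
\label{sec:notation}

The letter $C$ denotes a positive constant that may change from line to line, and $u\asymp v$ means $C^{-1}u\le v\le Cu$. The singular values of the differential of a map between surfaces are written $\sigma_1\ge\sigma_2$, and the Gauss curvature of $g$ is $K_g$. A continuous surjection is \textit{monotone} if its fibres are connected. A family of surfaces has \textit{bounded geometry} if the injectivity radii are uniformly bounded below, and the curvature and each of its covariant derivatives are uniformly bounded.

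\begin{lemma}\label{lem:levels}
In a pinched end, the metrics $\gamma_r$ with $r\ge1$ have uniformly bounded curvature and injectivity radius uniformly bounded below. For $1\le s\le t$ we have $\gamma_s\le\gamma_t$ and
\begin{equation}\label{growth}
C^{-1}e^{2a(t-s)}\gamma_s\le\gamma_t\le Ce^{2b(t-s)}\gamma_s .
\end{equation}
\end{lemma}
\begin{proof}
Riccati comparison places the principal curvatures of the level surfaces between $a\tanh(ar)$ and $b\coth(br)$; see \cite{BM}. Integration gives the inequalities, and the Gauss equation bounds the curvature. The exponential maps of the $\gamma_s$ are therefore local diffeomorphisms on a ball of fixed radius. A loop that is very short for $\gamma_t$ is at least as short for each $\gamma_s$ with $1\le s\le t$. So it lifts through the exponential map of $\gamma_s$ at its base point. Whether the lift closes up does not depend on $s$, and it closes up for $s=1$. Hence $\gamma_t$ has no very short geodesic loops, and Klingenberg's lemma bounds its injectivity radius.
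\end{proof}

For distinct $x,y\in Y$ let $t(x,y)$ be the least $r\ge1$ at which their $\gamma_r$-distance is at least $1$. By \eqref{growth}, replacing this last threshold by another positive number changes $t(x,y)$ by a bounded amount. It follows that $t(x,z)\ge\min\{t(x,y),t(y,z)\}-C$. For small $\eps>0$ there is then a metric $d\asymp e^{-\eps t}$ on $Y$ \cite[Chapter 14]{He}, called a \textit{visual metric}. Any two are quasisymmetrically equivalent. For each fixed $i_0>0$ there is $C$ such that, for large $r$,
\begin{equation}\label{balls}
B_{\gamma_{r+C}}(x,i_0)\subset B_d(x,e^{-\eps r})\subset B_{\gamma_{r-C}}(x,i_0).
\end{equation}
Suppose the end is the complement of a ball in a pinched Cartan--Hadamard manifold. Radial projection shows that points of a level surface at bounded ambient distance are at bounded intrinsic distance. So $t(x,y)$ is the Gromov product up to a bounded error, and we recover the usual visual metrics.

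The inequality in the next proposition is Pansu's \cite{P89}. We include a proof because his definition of conformal dimension differs slightly from ours.

\begin{prop}\label{prop:necessary}
The boundary of a pinched end is doubling and linearly locally contractible, and its conformal dimension is at most $1+b/a$.
\end{prop}
\begin{proof}
The first two claims follow from Lemma \ref{lem:levels} and \eqref{balls}, with $i_0$ below the injectivity radius.

Carrasco Piaggio \cite{CP} identified the conformal dimension of a compact, connected, doubling space with the critical exponent of the combinatorial modulus of annuli. We use the following consequence. Suppose that for every ball $B(x,R)$ there is a function $\chi$, equal to $1$ on $B(x,R)$ and to $0$ off $B(x,2R)$, with this property: for each fixed $\Lambda$, the sum
\begin{equation}\label{oscsum}
\sum_{y\in\cN}\Big(\osc_{B(y,\Lambda R')}\chi\Big)^p
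\end{equation}
over any $R'$-separated set $\cN$ tends to zero as $R'/R\to0$, uniformly in $x$, $R$ and $\cN$. Then $Q\le p$. Indeed, these oscillations are admissible weights for the modulus.

Let $p>1+b/a$, and choose $s\ge1$ with $e^{-\eps s}=R/C$ for a large constant $C$. We may take $\chi$ to be $1$-Lipschitz for $\gamma_s$ and supported in a set of bounded $\gamma_s$-area. Choose $t$ with $e^{-\eps t}=C\Lambda R'$. The balls in \eqref{oscsum} lie in small $\gamma_t$-balls with bounded overlap. Since $p>2$, Morrey's inequality bounds \eqref{oscsum} by $C_\Lambda\int|d\chi|^p_{\gamma_t}\,dA_{\gamma_t}$. By \eqref{growth}, the singular values of the identity $(Y,\gamma_t)\to(Y,\gamma_s)$ satisfy
\[ \sigma_1^p\le Ce^{-((p-1)a-b)(t-s)}\,\sigma_1\sigma_2 . \]
The integral is therefore at most $Ce^{-((p-1)a-b)(t-s)}$, which tends to zero.
\end{proof}

From now on $Z$ is a doubling, linearly locally contractible, closed connected surface, and $p>Q(Z)$ is fixed. After a quasisymmetric change of metric, $Z$ is Ahlfors $q$-regular with $2\le q<p$. In Sections \ref{sec:graphs}--\ref{sec:straight} constants depend only on $Z$ and $p$, unless a subscript indicates otherwise.

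\section{Separated graphs}
\label{sec:graphs}

In this section we construct, at each small scale, a graph on $Z$ whose parts stay a definite distance apart. The induction, in which the separation is allowed to shrink a bounded number of times, follows an idea of Mackay \cite{Ma}.

\begin{lemma}\label{lem:disc}
There is $L\ge2$ such that every small ball $B(x,t)$ lies in the interior of a closed topological disc contained in $B(x,Lt)$.
\end{lemma}
\begin{proof}
Let $L_0$ be the contractibility constant. The ball $B(x,t)$ lies in one component of $B(x,L_0t)$. So it lies in the interior of a compact connected subsurface $N\subset B(x,3L_0t)$. Each boundary curve of $N$ is null-homotopic in $U=B(x,3L_0^2t)$, and hence bounds a disc in $U$ \cite[Theorem 1.7]{Ep}. One of these discs contains $N$. Otherwise capping off $N$ would give a closed surface inside $U\ne Z$.
\end{proof}

Fix a small $r$ and use it as the unit of length. We take $r$ so small that Lemma \ref{lem:disc} applies to all the bounded radii that occur below. Let $\cN$ be a maximal $1$-separated subset of $Z$.

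An \textit{$s$-frame} consists of continua $V_v\supset B(v,\frac1{3L})$ for $v\in\cN$, called \textit{pieces}, and finitely many arcs, called \textit{links}. Each link joins two different pieces. Any two of these sets must be at distance at least $s$, unless they are a link and one of the two pieces it joins. The \textit{graph} of the frame has vertex set $\cN$ and one edge for each link.

\begin{lemma}\label{lem:frame}
There are constants $s,R>0$ such that, for every small $r$, some $s$-frame has the following properties. Its pieces and links have diameter at most $R$. Any $v,w\in\cN$ with $d(v,w)\le3$ are joined in its graph by a path of at most $R$ edges.
\end{lemma}
\begin{proof}
Start with no links and with discs $V_v\subset B(v,\frac13)$ from Lemma \ref{lem:disc}. We use two operations on an $s$-frame with $s\le\frac1{3L}$.

\textit{Shortening.} Put $t=s/(100L^2)$. Follow each link $\ell$ from one of its pieces $V$ until the first point $z_\ell$ at distance $t$ from the other piece $V'$. Add the part traversed to $V$, and replace $\ell$ by an arc in $B(z_\ell,2Lt)$ from $z_\ell$ to $V'$. The result is a $t$-frame with the same graph. The points $z_\ell$ are $s$-separated. They lie outside the old pieces, so they are at distance at least $s$ from $\cN$.

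\textit{Joining.} Suppose we have just shortened. Let $d(v,w)\le3$, and let $\cK\subset\cN$ contain the indices of all pieces that meet $U_{vw}=B(v,5L)$. Let $\cK_v$ be the component of $v$ in the subgraph spanned by $\cK$, and suppose $w\notin\cK_v$.

Choose discs $D_\ell$ with $B(z_\ell,4Lt)\subset D_\ell\subset B(z_\ell,s/25)$. They are disjoint and miss $\cN$. Join $v$ to $w$ by a path in $B(v,4L)$, and reroute it along the circles $\partial D_\ell$. The new path is at distance at least $2Lt$ from every link. Put $u=t/(10L)$. Follow the path from the last time it is within $u$ of a piece $V$ indexed by $\cK_v$ to the next time it is within $u$ of another piece $V'$. Connect the two ends to $V$ and $V'$ inside balls of radius $2Lu$, and extract an arc from $V$ to $V'$. This arc lies in $U_{vw}$. It is at distance at least $u$ from all other pieces and all links. Adding it as a link gives a $u$-frame in which $\cK_v$ is larger.

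By doubling, the pairs $\{v,w\}$ can be coloured with boundedly many colours so that the balls $U_{vw}$ of one colour are at mutual distance at least $3$. We treat the colours in turn. For each, we alternate the two operations, joining simultaneously for all pairs of that colour.

The numbers $t$ decrease geometrically, so links created in $U_{vw}$ stay there under later shortenings. During the treatment of one colour, a piece can therefore gain only two kinds of points: points within distance $1$ of the links attached to it at the start, and points of balls $U_{vw}$ that it already meets. Its diameter stays bounded in terms of the diameters at the start. So for each pair we can fix one set $\cK$ of bounded size, and $w\in\cK_v$ after boundedly many steps. The total number of operations is bounded, which gives $s$ and $R$.
\end{proof}

\section{A tower of surfaces}
\label{sec:tower}

For a triangulation $\cT$ we write $|\cT|$ for the surface built from equilateral triangles of side $1$. We first show how to pass from a fine triangulation of $Z$ to a coarse one. Triangulations with property (1) below were constructed by Bonk and Kleiner \cite{BK}, who also use coverings by Jordan domains. We need in addition a monotone map with a sharp Lipschitz bound.

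We use Tutte's theorem \cite{Tu} in the form proved by Floater \cite{Fl}. Map the boundary vertices of a triangulated disc, in cyclic order, to the corners of a strictly convex polygon. Suppose each interior vertex goes to a convex combination, with positive weights, of the images of its neighbours. Then the piecewise affine extension is a homeomorphism onto the polygon.

\begin{prop}\label{prop:coarsen}
There are constants $C_0,\mu_0,r_0$ with the following property. Let $r\le r_0$ and $\mu\le\mu_0$, and let $\cT'$ be a triangulation of $Z$ whose triangles have diameter at most $\mu r$. Then there are a triangulation $\cT$ of $Z$ and a piecewise linear map $\Phi\colon|\cT'|\to|\cT|$ such that:
\begin{enumerate}
\item The triangles of $\cT$ have diameter at most $C_0r$, and each ball of radius $r$ meets at most $C_0$ of them.
\item $\Phi$ is $C\mu$-Lipschitz and is a uniform limit of homeomorphisms. As a map of $Z$ it moves points by at most $Cr$.
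\item Given $\mu$ and a bound on the number of triangles of $\cT'$ meeting a ball of radius $r$, the restrictions of $\Phi$ to these triangles belong, up to isometry, to a fixed finite list.
\end{enumerate}
\end{prop}
\begin{proof}
Take $r=1$ and the frame of Lemma \ref{lem:frame}, and let $\mu_0=s/100$. Let $n\asymp1/\mu$ be the largest even integer not exceeding $s/(20\mu)$. Write $\dist$ for the graph distance in the $1$-skeleton of $\cT'$.

\textit{Step 1. Moving the frame into the $1$-skeleton.} Replace each piece by the $1$-skeleton of the triangles that meet it. Replace each link by an edge path, in the triangles that meet it, joining the two new pieces. Sets that were separated are now at graph distance at least $10n$.

Follow each link from one of its pieces until its graph distance from the other piece is $n$. Add the part traversed to the first piece, and replace the link by a shortest edge path from the point reached to the second. Finally replace each piece by a spanning tree. We obtain a graph $\Gamma$ made of disjoint trees and disjoint links of length $n$.

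Let $H$ be the graph of the frame, with edges of length $2$. Let $f\colon\Gamma\to H$ collapse the trees and map the links linearly. Two vertices of $\Gamma$ at graph distance less than $n$ lie in one tree, in one link, or in a link and one of its trees. The vertex $k$ steps from an end of a link is at graph distance $k$ from the tree at that end. Hence
\begin{equation}\label{flip}
d_H(f(x),f(y))\le 2\dist(x,y)/n\qquad\text{if }\dist(x,y)<n .
\end{equation}

\textit{Step 2. A subgraph with small embedded faces.} Every simple cycle of $H$ lifts to a unique Jordan curve in $\Gamma$. We claim that each $x\in Z$ lies inside a disc $D_x$ of bounded diameter whose boundary is such a lift.

Take a large constant $R_1$, a disc $D$ with $B(x,R_1)\subset D\subset B(x,LR_1)$, and a disc $D'\supset B(x,2LR_1)$ of bounded diameter. Divide $\partial D$ into arcs of diameter at most $1$, and choose points of $\cN$ within distance $1$ of the division points. By Lemma \ref{lem:frame}, a closed walk in $\Gamma$ follows $\partial D$ at a distance bounded independently of $R_1$. By Lemma \ref{lem:disc}, this walk is homotopic to $\partial D$ in $D'\setminus\{x\}$ when $R_1$ is large. Modulo $2$ it is a sum of lifts of simple cycles, all contained in $D'\setminus\{x\}$. One of them has odd winding number about $x$, which proves the claim.

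Choose a minimal family of the open discs $D_x$ that covers $Z$. If two of them meet, neither contains the other, so each boundary has points on both sides of the other. The intersection of the boundaries is then disconnected. Two paths in a tree have connected intersection, so the two cycles of $H$ share at least two vertices. Since $Z$ is connected, the union $H_0$ of all these cycles has no cut vertex.

Let $\Gamma_0\subset\Gamma$ consist of the links of $H_0$ and, in each tree, the smallest subtree containing their endpoints. Then $\Gamma_0$ is connected. Each of its faces lies in some $D_x$, and so is an open disc of bounded diameter. Collapsing the trees embeds $H_0$ in a surface homeomorphic to $Z$, with the same faces. If a face had two corners at one vertex, a Jordan curve through these corners would show that vertex to be a cut vertex. Hence each closed face $F$ of $\Gamma_0$ is a triangulated disc, bounded by the lift of a simple cycle of some length $m$. As the links are separated, $2\le m\le C$ and $H_0$ has bounded valence.

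Let $\cT$ be the barycentric subdivision of the cell complex defined by $H_0$. The cell of $|\cT|$ corresponding to $F$ is identified, by a uniformly bi-Lipschitz piecewise linear map, with a regular $2m$-gon $P_F$ of side $1$.

\textit{Step 3. Extension over the faces.} The map $f\colon\partial F\to\partial P_F$ is monotone, and by \eqref{flip} it is $C/n$-Lipschitz for $\dist$. Extending each coordinate gives a map from the vertices of $F$ to $\bR^2$ under which every edge has length at most $C/n$.

Move the boundary vertices by an arbitrarily small amount, so that they become the corners of a strictly convex polygon in the same cyclic order. Keeping them fixed, minimize
\[ \sum_{e}\big(n^{-2}+|e|^2\big)^{k/2} \]
over the positions of the interior vertices. Here $|e|$ is the length of the image of the edge $e$, and $k\ge2$ is so large that $F$ has at most $2^k$ edges. Comparison with the extension just found shows that the minimizer has $|e|\le C/n$ for all $e$. Its Euler--Lagrange equations make each interior vertex a convex combination of its neighbours with positive weights. By Tutte's theorem it defines a homeomorphism.

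Let the perturbation tend to zero. A subsequence converges to a $C/n$-Lipschitz extension $F\to P_F$ of $f$. It is monotone, being a uniform limit of homeomorphisms. We choose one such extension for each combinatorial type of face and boundary data, which gives (3).

\textit{Step 4. Conclusion.} The extensions fit together to form $\Phi$. The fibres of $f$ on $\Gamma_0$ are connected, so $\Phi$ is monotone. A monotone map between homeomorphic closed surfaces is a uniform limit of homeomorphisms \cite{Yo}. We use a homeomorphism within $\frac1{10}$ of $\Phi$ to carry $\cT$ to $Z$. Each of its triangles then lies in a union of faces that share a vertex with the corresponding face $F$. The faces have bounded diameter, and boundedly many meet a unit ball. This gives (1) and (2), with $C_0$ independent of $\mu$.
\end{proof}

We now iterate. Fix a small $\delta>0$ and put $r_j=r_0\delta^j$.

\begin{prop}\label{prop:tower}
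There are closed Riemannian surfaces $(\Sigma_j,g_j)$, $j\ge0$, with distance functions $d_j$, and maps $\Phi_j\colon\Sigma_{j+1}\to\Sigma_j$ and $\pi_j\colon\Sigma_j\to Z$, such that:
\begin{enumerate}
\item The $\Sigma_j$ have bounded geometry, with bounds independent of $\delta$. Their injectivity radii are at least $100$, and $|K_{g_j}|\le10^{-4}$.
\item $\Phi_j$ is $C\delta$-Lipschitz and is a uniform limit of homeomorphisms. The preimage of a unit ball has area and diameter at most $C\delta^{-q}$.
\item Let $A_j$ be $\Phi_j^*g_j$ divided by its $g_{j+1}$-trace, or $\frac12g_{j+1}$ where that trace vanishes. For every $\tau>0$ there are smooth positive semidefinite tensors of trace $1$ that are within $\tau$ of $A_j$ in $L^1$ on every unit ball, and whose derivatives of each order are bounded independently of $j$.
\item The image of $\pi_j$ is $Cr_j$-dense, and $d(\pi_j\Phi_jx,\pi_{j+1}x)\le Cr_j$. For each $t$ there is $C_t$ such that
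\begin{align*}
d_j(x,y)\le t&\ \Longrightarrow\ d(\pi_jx,\pi_jy)\le C_tr_j,\\
d(\pi_jx,\pi_jy)\le tr_j&\ \Longrightarrow\ d_j(x,y)\le C_t .
\end{align*}
\end{enumerate}
\end{prop}
\begin{proof}
Given $J$, apply Proposition \ref{prop:coarsen} with $r=r_J$ to a sufficiently fine triangulation of $Z$. Then apply it with $\mu=C_0\delta$ and $r=r_{J-1},\dots,r_0$ in turn. This gives triangulations $\cT_J,\dots,\cT_0$ and maps $\Phi_j$ between them.

Let $\pi_j$ send a point of $|\cT_j|$ to the position in $Z$ of a nearest vertex. Then (4) holds. For the last implication, join the two points inside a disc from Lemma \ref{lem:disc} and count the triangles met. The preimage under $\Phi_j$ of a unit ball is connected, and lies in a ball of $Z$ of radius $Cr_j$. By $q$-regularity it meets at most $C\delta^{-q}$ triangles of $\cT_{j+1}$. This gives (2).

For fixed $j$ there are finitely many possibilities for the abstract complex $\cT_j$ and the map $\Phi_j$. Along a diagonal sequence $J\to\infty$ these stabilize, and the positions of the vertices converge. We obtain an infinite tower with the same properties.

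It remains to smooth the surfaces. Near a vertex the metric of $|\cT_j|$ is $dt^2+c^2t^2d\omega^2$, with finitely many possible $c$. For $t\le\frac14$ replace $ct$ by a smooth positive function that equals $t$ near $0$ and $ct$ near $\frac14$. Then multiply all the metrics by one large constant. This is a uniformly bi-Lipschitz change, and it gives (1). Only finitely many tensors $A_j$ occur on the triangles of $\cT_{j+1}$, by Proposition \ref{prop:coarsen}(3). Approximating each by a smooth tensor equal to $\frac12g_{j+1}$ near the boundary of the triangle gives (3).
\end{proof}

We match the local orientations of $\Sigma_{j+1}$ and $\Sigma_j$ by a homeomorphism close to $\Phi_j$. Since $\Phi_j$ is piecewise linear and is a limit of homeomorphisms, its Jacobian $J$ is nonnegative, and $\int_{\Phi_j^{-1}(B)}J=\area(B)$ for every ball $B$.

\section{Straightening the maps}
\label{sec:straight}

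The maps $\Phi_j$ have small $p$-energy over each unit ball, because $p>q$. In this section we turn this integral bound into a pointwise one. The model is a $p$-harmonic function $u$ in the plane together with its conjugate. They define a map with singular values $|\nabla u|$ and $|\nabla u|^{p-1}$.

\begin{prop}\label{prop:straight}
If $\delta$ is small enough, there are diffeomorphisms $G_j\colon\Sigma_{j+1}\to\Sigma_j$ with $d_j(G_j,\Phi_j)\le1$ whose singular values satisfy
\begin{equation}\label{sing}
\sigma_1^{\,p-1}\le\sigma_2\le\sigma_1\le\tfrac12
\end{equation}
at every point. The metrics $G_j^*g_j$ and $g_{j+1}$ are uniformly equivalent, and the derivatives of one with respect to the other are bounded independently of $j$.
\end{prop}

We need the following compactness statement for maps of the closed unit disc.

\begin{lemma}\label{lem:CL}
Given $C,\eps>0$ there is $\eta>0$ with the following property. Let $\psi$ be an orientation preserving homeomorphism of the closed unit disc that fixes $1,i,-1$. Let $f$ be a continuous complex function on the disc, locally Lipschitz in the interior, with
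\[ |f-\psi|\le\eta,\qquad\int|Df|^2\le C,\qquad\int|\bar\partial f|^2\le\eta . \]
Then $|\psi(z)-z|\le\eps$ for all $z$.
\end{lemma}
\begin{proof}
Take a sequence of such pairs with $\eta\to0$. By the Courant--Lebesgue lemma, for each point and each small $t$ there is a circle or circular crosscut about that point, of radius between $t$ and $\sqrt t$, whose $f$-image has length at most $C/\sqrt{\log(1/t)}$. The diameter of its $\psi$-image exceeds this by at most $2\eta$. As $\psi$ is a homeomorphism fixing three boundary points, the enclosed region also has small image. So a subsequence converges uniformly on the closed disc. The limit is holomorphic inside, maps the circle to itself with degree one, and fixes three of its points. It is therefore the identity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straight}]
Write $\Phi\colon(\Sigma,g)\to(S,g_S)$ for $\Phi_j$, and $A$ for $A_j$. Let $\rho=C\delta$ bound the Lipschitz constant of $\Phi$. Let $\Psi$ be a homeomorphism, as close to $\Phi$ as we need. Integrals over $\Sigma$ are taken with $dA_g$ unless stated otherwise. For $y\in S$ put $N_y=\Phi^{-1}(B(y,10))$. Then
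\begin{equation}\label{energy}
\rho^p\area(N_y)\le C\delta^{p-q}.
\end{equation}
We will fix a small $\lambda>0$, then a small $\eps\le\lambda$, and then $\delta$, with $\rho\le\lambda/4$. The constants $C$ are independent of all three.

\textit{Step 1. A family of metrics.} Let $P\subset S$ be a maximal $1$-separated set. For $y\in P$ choose $x_y\in\Phi^{-1}(y)$, and call $E_y=\overline B(x_y,1)$ a \textit{hole}. The balls $B(x_y,5)$ are disjoint. Let $\Omega$ be the complement of the holes. Choose a cutoff function $\beta$ with uniformly bounded derivatives, equal to $1$ on the balls $B(x_y,3)$ and to $0$ off the balls $B(x_y,4)$.

For $\phi\in\bR$ put $v=\min\{1,e^\phi/\lambda\}$. Choose a smooth nondecreasing function $\vartheta\colon\bR\to(0,1]$ that is constant for $e^\phi\le\rho$, equals $1$ for $e^\phi\ge\lambda$, and satisfies
\[ \vartheta(\phi)\asymp\max\{v,\rho/\lambda\}^{2(p-2)} . \]
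Let $\tilde A$ be an approximation to $A$ as in Proposition \ref{prop:tower}(3), to be specified in Step 3. For a function $\phi$ define
\[ \theta=\beta+(1-\beta)\vartheta(\phi),\qquad \gbar=(1-\theta)\tilde A+\theta g,\qquad h=e^{2\phi}\,\gbar . \]
Thus $\gbar=g$ near the holes and wherever $e^\phi\ge\lambda$. The eigenvalues $\nu_1\ge\nu_2$ of $\gbar$ with respect to $g$ satisfy $\frac12\le\nu_1\le1$ and $\nu_2\ge\theta$. In particular
\begin{equation}\label{ratio}
\sqrt{\nu_2/\nu_1}\ge C^{-1}v^{p-2},\qquad dA_h\ge C^{-1}\lambda^2v^p\,dA_g .
\end{equation}

\textit{Step 2. A hyperbolic metric in the family.} We solve
\begin{equation}\label{pde}
K_h=-1\ \text{ in }\Omega,\qquad\phi=0\ \text{ on }\partial\Omega .
\end{equation}
Regard $h$ as a function of the point and of the value of $\phi$. Since $\tilde A\le g$, the tensor $\dot h=\partial h/\partial\phi=2h+e^{2\phi}\theta_\phi(g-\tilde A)$ is positive definite. In coordinates, the terms of $K_h$ containing second derivatives of $\phi$ are
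\[ -\frac1{2\det h}\big(\dot h_{22}\phi_{11}-2\dot h_{12}\phi_{12}+\dot h_{11}\phi_{22}\big). \]
The remaining terms form a quadratic polynomial in $d\phi$ with smooth coefficients depending on the point and on $\phi$. So \eqref{pde} is a quasilinear elliptic equation with quadratic growth in the gradient.

Every solution is bounded. Near a positive maximum we would have $\gbar=g$ and $\Delta\phi=e^{2\phi}+K_g>0$. Hence $\phi\le0$. For a lower bound, let $\gbar_0$ be the metric $\gbar$ for $e^\phi\le\rho$, which does not depend on $\phi$. Solve
\[ \Delta_{\gbar_0}\psi_0=K_{\gbar_0}+1\ \text{ in }\Omega,\qquad\psi_0=0\ \text{ on }\partial\Omega . \]
The metric $\gbar_0$ has bounded geometry, and every point is within a bounded distance of a hole, with bounds depending on $\delta$ and $\lambda$. So its Brownian motion reaches a hole in bounded expected time, and $|\psi_0|\le C_{\delta,\lambda}$. At an interior minimum of $\phi-\psi_0$ with $e^\phi<\rho$ we would have $\Delta_{\gbar_0}(\phi-\psi_0)=e^{2\phi}-1<0$. Therefore
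\[ \log\rho-2\sup|\psi_0|\le\phi\le0 . \]

For bounded solutions of such equations, the estimates of Ladyzhenskaya and Ural'tseva give $C^{1,\alpha}$ bounds, in the interior and up to the boundary \cite[Chapters 13--15]{GT}. Schauder theory then bounds the higher derivatives. All of this applies as well when $\tilde A$ is replaced by $t\tilde A+(1-t)g$ with $0\le t\le1$. At $t=0$ the equation is $\Delta\phi=e^{2\phi}+K_g$, which has a unique solution, and that solution is nondegenerate. By Leray--Schauder degree, \eqref{pde} has a solution.

Fix one, and extend it by $0$ over the holes. Then $\gbar$ is a smooth metric on $\Sigma$. The estimates are local, so $\gbar$ is uniformly equivalent to $g$ and has bounded derivatives, independently of $j$.

\textit{Step 3. The map $\Phi$ is almost conformal for $\gbar$.} Define the energy density $e$ by $e\,dA_g=\frac12|D\Phi|^2_{\gbar}\,dA_{\gbar}$. Then $e\ge J$, and $e-J$ measures the failure of conformality. We claim that, for fixed $\lambda$,
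\begin{equation}\label{defect}
\sup_{j,y}\int_{N_y}(e-J)\longrightarrow0\qquad\text{as }\delta\to0 .
\end{equation}

First suppose $\tilde A=A$ at a point where $D\Phi\ne0$. Let $s_1\ge s_2$ be the singular values of $D\Phi$ there, and put $k=\sqrt{\nu_2/\nu_1}$. The eigenvalues of $A$ are $s_i^2/(s_1^2+s_2^2)$, so $s_2/s_1\le k\le s_2/s_1+\sqrt{2\theta}$. Therefore
\[ e=\tfrac12\big(s_1^2k+s_2^2/k\big)\le J+\rho^2\sqrt\theta . \]
Since $\theta\ge\min\vartheta>0$, replacing $A$ by $\tilde A$ adds at most $C_{\delta,\lambda}|A-\tilde A|$, whatever $\phi$ is. We choose $\tilde A$ so that this error has integral at most $\delta$ over each $N_y$. Also $\sqrt\theta\le\sqrt\beta+Cv^{p-2}+C(\rho/\lambda)^{p-2}$. With \eqref{energy} this gives
\begin{equation}\label{ebound}
e\le J+C\rho^2v^{p-2}+e',\qquad\int_{N_y}e'\le C_\lambda\delta^{p-q}+C\delta,
\end{equation}
for some $e'\ge0$. It remains to bound the integral of $v^p$.

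Consider balls $B\subset S$ of two kinds: those of radius $\frac12$ centred on $P$, and those of radius $\frac1{10}$ centred at distance at least $\frac15$ from $P$. The concentric balls of half the radius cover $S$. The domain $U=\Psi^{-1}(B)\cap\Omega$ is an annulus in the first case and a disc in the second. Let $h_U$ be the complete metric of curvature $-1$ on $U$ conformal to $h$. The Schwarz lemma of Ahlfors \cite{Ah} gives $h\le h_U$. In both cases $h_U$ has the form $dt^2+\cosh^2t\,ds^2$, and the positive function $w=(\cosh t)^{-1/2}$ satisfies $\Delta w\le-w/4$. So the spectrum of $h_U$ lies in $[\frac14,\infty)$. By conformal invariance of the Dirichlet integral, every Lipschitz $\chi$ with compact support in $U$ satisfies
\begin{equation}\label{mckean}
\int\chi^2\,dA_h\le4\int|d\chi|^2_{\gbar}\,dA_{\gbar}.
\end{equation}

Let $\zeta$ be the composition with $\Phi$ of a uniformly Lipschitz cutoff function, equal to $1$ on $\frac12B$ and to $0$ off $\frac34B$. Apply \eqref{mckean} to $\chi=\xi\zeta^{p/2}$, where $\xi$ vanishes near the holes and equals $1$ off the balls $B(x_y,2)$. On these balls $\gbar=g$ and $v\le1$, so the factor $\xi$ contributes only a constant. For small $\delta$, \eqref{ratio} and \eqref{ebound} give
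\[ \lambda^2\int\zeta^pv^p\le C+C\int\zeta^{p-2}e\le C+C\int\rho^2(\zeta v)^{p-2}. \]
By Young's inequality, the last term is at most half the left side plus $C_\lambda\rho^p\area(\operatorname{supp}\zeta)$. Using \eqref{energy} and summing over boundedly many balls, we get $\int_{N_y}v^p\le C_\lambda$. H\"older's inequality now gives
\[ \int_{N_y}\rho^2v^{p-2}\le C_\lambda\,\delta^{2(p-q)/p}. \]
Together with \eqref{ebound}, this proves \eqref{defect}.

\textit{Step 4. The diffeomorphism.} For $y\in P$ choose a uniformly bi-Lipschitz isothermal chart $z_y$ on $B(y,10)$ such that $D_y=\{|z_y|\le1\}$ lies between $B(y,5)$ and $B(y,9)$. Let $W_y$ be the conformal map from the Jordan domain $(\Psi^{-1}(D_y),\gbar)$ onto $D_y$ that agrees with $\Psi$ at the three boundary points corresponding to $1,i,-1$. Apply Lemma \ref{lem:CL} to $\Psi\circ W_y^{-1}$ and $\Phi\circ W_y^{-1}$, read in the chart $z_y$. By \eqref{defect}, $W_y$ is within $\eps$ of $\Phi$ when $\delta$ is small.

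The transition maps $W_y\circ W_{y'}^{-1}$ are conformal and within $2\eps$ of the identity. By the Cauchy estimates they are $O(\eps)$-close to the identity in every $C^k$ norm, on slightly smaller sets. Let $\zeta_y$ be a bump function supported in $B(y,2)$ and equal to $1$ on $B(y,\frac32)$. Define $G(x)$ to be the centre of mass of the points $W_y(x)$, with weights $\zeta_y(W_y(x))$. Then $G\circ W_y^{-1}$ is $O(\eps)$-close to the identity in every $C^k$ norm on $B(y,2)$. So $G$ is a local diffeomorphism within $C\eps$ of $\Phi$. It is homotopic to $\Psi$, and hence is a diffeomorphism.

Let $m$ be the metric conformal to $\gbar$ with the same area element as $G^*g_S$. These two metrics are $O(\eps)$-close in $C^2$. For small $\eps$ we have $|K_m|\le2\cdot10^{-4}$, the injectivity radius of $m$ is at least $50$, and the points $x_y$ are $0.9$-separated and $1.1$-dense for $m$.

\textit{Step 5. The bound $m\le Ch$ on $\Omega$.} Let $\ell$ vanish on $[3,\infty)$ and satisfy $\ell'(t)=-(3-t)^3/(54t)$ on $(0,3)$. Then $\ell\ge0$ and $\ell(t)=\frac12\log(1/t)+O(1)$ near $0$. If $t$ is the $m$-distance from a point, then $\Delta_mt\le1/t+10^{-4}t$, and so
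\[ \Delta_m\ell(t)\ge\frac{(3-t)^2}{20t}\qquad\text{for }0<t<3 . \]
Put $\psi_1=\sum_y\ell(d_m(\cdot,x_y))$, and now let $t\le1.1$ be the $m$-distance to the nearest $x_y$. Then $\Delta_m\psi_1\ge1/(6t)$ and $1\le e^{2\psi_1}\le C/t$. For a small constant $\tau$, the metric $m'=\tau^2e^{2\psi_1}m$ therefore has curvature at most $-1$ away from the points $x_y$.

On $B(x_y,3)$ the map $W_y$ is univalent and conformal for $g$, with bounded image. By the Koebe theorems there is a number $\omega\le C$ such that $m\asymp\omega^2g$ and $t\asymp\omega$ on $\partial E_y$. There $m'\le C\tau^2\omega g$, while $h=g$. After decreasing $\tau$ by a fixed factor, $m'\le h$ on $\partial\Omega$. The function $u=\frac12\log(m'/h)$ satisfies $\Delta_hu\ge e^{2u}-1$, so it has no positive interior maximum. Thus $\tau^2m\le m'\le h$ on $\Omega$.

\textit{Step 6. The singular values.} The open set $O=\{e^\phi>\lambda\}$ contains the holes, and $\gbar=g$ on it. Off $O$, Step 5 gives $m\le C\lambda^2g$. We claim that the same bound holds everywhere, with a larger constant.

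Fix $x$, and take a uniform isothermal coordinate for $g$ on $B(x,1)$. Let $F=z_y\circ W_y$, where $y\in P$ is nearest to $\Phi(x)$. Then $|DF|^2$ is subharmonic on $O\cap B(x,1)$, and is at most $C_1\lambda^2$ off $O$ for some constant $C_1$. So $\max\{|DF|^2-2C_1\lambda^2,0\}$ is subharmonic on $B(x,1)$. Its integral is at most twice the area of $F(B(x,1))$, which is at most $C(\eps+\rho)^2\le C\lambda^2$. The mean value inequality proves the claim.

Since $m$ is conformal to $\gbar$ and close to $G^*g_S$, the claim, Step 5 and \eqref{ratio} give
\[ \sigma_1\le C\lambda v,\qquad\frac{\sigma_2}{\sigma_1}\ge C^{-1}v^{p-2}\ge C^{-1}\Big(\frac{\sigma_1}{C\lambda}\Big)^{p-2}. \]
Here $C$ is independent of $\lambda$, and $p>2$. So \eqref{sing} holds when $\lambda$ is small.

Finally, the functions $z_y\circ W_y$ are bounded and harmonic for $\gbar$. Their derivatives on $\Phi^{-1}(B(y,4))$ are therefore bounded independently of $j$. This set is connected and is covered by boundedly many unit balls. By the Koebe distortion theorem, $|DW_y|$ varies on it by a bounded factor. Its image contains a unit ball, so $|DW_y|$ is also bounded below. These bounds depend on $\delta$ and $\lambda$ but not on $j$, and they give the last assertion of the proposition.
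\end{proof}

\section{Construction of the metric}
\label{sec:metric}

Fix $\delta$ as in Proposition \ref{prop:straight}. Constants may now depend on it. Use the maps $G_j$ to identify every $\Sigma_j$ with $Y=\Sigma_0$. The $g_j$ become metrics on $Y$ with $4g_j\le g_{j+1}\le Cg_j$. For distinct $x,y\in Y$ let $j(x,y)$ be the least $j$ with $d_j(x,y)\ge1$.

\begin{lemma}\label{lem:limit}
The maps $\pi_j$ converge to a homeomorphism $\pi\colon Y\to Z$, and $d(\pi x,\pi y)\asymp\delta^{j(x,y)}$.
\end{lemma}
\begin{proof}
By Proposition \ref{prop:tower}(4) and the bound $d_j(G_j,\Phi_j)\le1$, we have $d(\pi_j,\pi_{j+1})\le Cr_j$. So the limit exists, and the two implications in Proposition \ref{prop:tower}(4) hold with $\pi$ in place of $\pi_j$. Let $j=j(x,y)$. If $j>0$ then $d_{j-1}(x,y)<1$, which gives the upper bound. Since $d_{j+k}(x,y)\ge2^k$, we get $d(\pi x,\pi y)>r_{j+k}$ for a fixed large $k$. Thus $\pi$ is continuous and injective. Its image is dense and compact, so it is onto.
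\end{proof}

Inequality \eqref{sing} pinches the two rates of expansion against each other at each point, but their size varies over $Y$. We correct this by a change of time that depends on the point. The tangential curvature terms are then made negligible by rescaling, as in Heintze's construction of homogeneous metrics \cite{Hz}.

\begin{prop}\label{prop:metric}
For every $\kappa>p-1$ and $\eps>0$ there is a pinched end with cross-section $Y$ and
\[ -(\kappa+\eps)^2\le\sec\le-(1-\eps)^2, \]
for whose visual metrics $\pi$ is quasisymmetric. If $Y$ is a sphere, the end is the complement of a ball in a Cartan--Hadamard manifold with the same curvature bounds.
\end{prop}
\begin{proof}
\textit{Step 1. The change of time.} Let $e^{\mu_j}\le e^{\mu_j'}$ be the singular values of the identity $(Y,g_j)\to(Y,g_{j+1})$. By \eqref{sing}, $\log2\le\mu_j$ and $\mu'_j\le(p-1)\mu_j$. The functions $\mu_j$ are uniformly bounded and uniformly Lipschitz for $g_j$. Smoothing them gives functions $\tau_j\asymp1$, with uniformly bounded $g_j$-derivatives, such that
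\[ e^{2\tau_j}g_j\le g_{j+1}\le e^{2\kappa\tau_j}g_j . \]
Put $u_j=\tau_0+\dots+\tau_{j-1}$, with $u_0=0$. Then
\begin{equation}\label{rates}
e^{2(u_j-u_i)}g_i\le g_j\le e^{2\kappa(u_j-u_i)}g_i\qquad(i\le j).
\end{equation}
The connections of $g_j$ and $g_{j+1}$ differ by a bounded tensor. Taking norms and Hessians in the metric indicated, we get
\begin{align*}
|du_{j+1}|_{j+1}&\le\tfrac12\big(|du_j|_j+C\big),\\
|\nabla^2u_{j+1}|_{j+1}&\le\tfrac14\big(|\nabla^2u_j|_j+C|du_j|_j+C\big).
\end{align*}
So the first two $g_j$-derivatives of $u_j$ are uniformly bounded.

Fix a compactly supported smooth function $\chi\ge0$ that equals $1$ on $[-\sup\tau_j,\sup\tau_j]$. For a large $T$ and $k\ge1$ define
\[ \hat g_k=\sum_j\chi(u_j-kT)\,g_j . \]
Let $\hat g_0$ be any fixed metric on $Y$, round of curvature $1$ if $Y$ is a sphere. At each point boundedly many terms of the sum are nonzero. There $\hat g_k$ is comparable to any $g_j$ with $|u_j-kT|\le C$, and has bounded $C^2$ norm with respect to it. By \eqref{rates},
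\[ C^{-1}e^{2T}\hat g_k\le\hat g_{k+1}\le Ce^{2\kappa T}\hat g_k, \]
with $C$ independent of $T$. Write $\hat g_{k+1}=e^{2T}\hat g_k(e^{2TB_k}\,\cdot,\cdot)$, where $B_k$ is self-adjoint for $\hat g_k$. Given a small $\eta>0$, the eigenvalues of $B_k$ lie in $[-\eta,\kappa-1+\eta]$ once $T$ is large. The first two derivatives of $B_k$ are bounded by a constant depending on $T$.

\textit{Step 2. The curvature.} Choose a smooth function $\beta$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$, with $0\le\beta'\le1+\eta$. Let $R$ be large. For $r=R+kT+t$ with $0\le t\le T$ set
\[ \gamma_r=e^{-2kT}\sinh^2r\;\hat g_k\big(e^{2T\beta(t/T)B_k}\,\cdot,\cdot\big). \]
This is smooth in $r\ge R$. The shape operator of the level surfaces of $dr^2+\gamma_r$ is
\[ \mathcal S=(\coth r)\,I+\beta'(t/T)B_k . \]
For large $R$, its eigenvalues $s_1,s_2$ lie between $1-C\eta$ and $\kappa+C\eta$. In particular the level surfaces are convex. Also $|\partial_r\mathcal S|\le C_\eta/T+Ce^{-2R}$.

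The metric $\gamma_r$ is a constant of size at least $e^{2R}/16$ times a metric that is uniformly equivalent to $\hat g_k$ and bounded in $C^2$, with bounds depending on $T$. Hence its Gauss curvature and the tangential derivative of $\mathcal S$ are $O_T(e^{-R})$. Use an orthonormal frame consisting of $\partial_r$ and eigenvectors of $\mathcal S$. By the Riccati, Gauss and Codazzi equations, the curvature operator in this frame is diagonal with entries
\[ -s_1^2,\qquad-s_2^2,\qquad-s_1s_2, \]
up to an error $O_\eta(1/T)+O_T(e^{-R})$. Choosing $\eta$, then $T$, then $R$ gives the curvature bounds.

Near $r=R$ the metric is $dr^2+\sinh^2r\,\hat g_0$. If $Y$ is a sphere, it extends over a ball of radius $R$ in hyperbolic space. The result is a complete metric on $\bR^3$ with the same bounds.

\textit{Step 3. The boundary.} Constants may now depend on $T$ and $R$. Since $du_j$ is bounded, $\gamma_{R+u_j(x)}$ is uniformly comparable to $g_j$ on the $g_j$-ball of radius $1$ about $x$. With \eqref{growth} this shows that
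\[ t(x,y)=u_{j(x,y)}(x)+O(1). \]
The increments $u_{j+1}(x)-u_j(x)$ lie between two positive constants. So for distinct $x,y,z$, the differences $t(x,y)-t(x,z)$ and $j(x,y)-j(x,z)$ are comparable, up to a bounded additive error. The first determines the ratio of the visual distances from $x$ to $y$ and to $z$, up to a bounded factor. By Lemma \ref{lem:limit}, the second determines $d(\pi x,\pi y)/d(\pi x,\pi z)$ in the same sense. Hence $\pi$ is quasisymmetric.
\end{proof}

We can now prove the results stated at the beginning.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:necessary} gives the necessity in (1) and the bound $b/a\ge Q(Z)-1$. Conversely, let $Z$ be a doubling, linearly locally contractible, closed connected surface. For any $p>Q(Z)$, Proposition \ref{prop:metric} realizes $Z$ with $b/a$ arbitrarily close to $p-1$. When $Z$ is a sphere it does so by a Cartan--Hadamard manifold. Letting $p$ decrease to $Q(Z)$ completes the proof.
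\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:qi} and \ref{cor:holder}]
Two Cartan--Hadamard manifolds with pinched negative curvature are quasi-isometric if and only if their boundaries are quasisymmetric \cite{BS}. So Corollary \ref{cor:qi} is Theorem \ref{thm:main} applied to $Z=\Minf$.

For Corollary \ref{cor:holder}, the inequalities $2^jd_0\le d_j\le C^jd_0$ and Lemma \ref{lem:limit} show that $\pi\colon(Y,g_0)\to Z$ is bi-H\"older. The quasisymmetric change of metric made in Section \ref{sec:notation} is also bi-H\"older, because $Z$ is compact and connected \cite[Chapter 11]{He}.
\end{proof}

\end{document}
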